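# Noncompactness for the constant $Q_{2N}$-curvature problem in every dimension $n>2N$

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $N\ge2$. Every closed connected manifold of dimension $n>2N$ carries a smooth, non-locally-conformally-flat metric whose GJMS operator of order $2N$ is invertible with positive Green function, and whose constant $Q_{2N}$-curvature equation has an unbounded sequence of positive solutions. Earlier examples required $n\ge 2N+17$ or more. Consequently, the positive mass hypothesis in the sharp compactness theorem cannot be removed in any dimension when $N\ge2$.

## 1. Introduction

Let $(M^n,g)$ be closed, with $n>2N$, and let $P_g$ be the GJMS operator with leading part $(-\Delta_g)^N$ [GJMS]. Put
$$a=\frac{n-2N}{2},\qquad p=\frac{n+2N}{n-2N},\qquad Q_g=\frac1aP_g1 .$$
Conformal metrics of constant positive $Q$-curvature correspond, up to scale, to solutions of
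$$P_gu=u^p,\qquad u>0. \tag{1}$$
The standard operator hypothesis in the compactness theory of (1) is
$$\ker P_g=0,\ \text{ and the Green function } G_g \text{ is positive off the diagonal.}\tag{P}$$

**Previous results.** Gong, Kim and Wei [GKW2, Theorem 1] proved that $S^n$ carries a smooth, non-locally-conformally-flat metric satisfying (P) for which the solutions of (1) are unbounded, in the following dimensions.

| $N$ | 1 | 2, 3 | 4, 5 | 6–8 | 9–17 | $\ge18$ |
|---|---|---|---|---|---|---|
| $n-2N\ge$ | 23 | 21 | 20 | 19 | 18 | 17 |

The cases $N=1,2,3$ come from Brendle and Brendle–Marques [B, BM], Wei–Zhao [WZ], and [GKW1], respectively.

In all lower dimensions, [GKW3, Theorem 1.1] proves compactness under (P) and a positive mass hypothesis, extending [KMS, LX, GKW1, MP]. Outside the round conformal class, the mass hypothesis follows from (P) when $N=1$. It also follows when $N=2$ and the Yamabe invariant is positive; see [GKW3] and its references. In general it has remained an assumption.

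**New results.** We remove the dimension restriction for all $N\ge2$, on every manifold.

**Theorem 1.** *Let $N\ge2$, and let $M$ be any closed connected manifold of dimension $n>2N$. There is a smooth metric $g$ on $M$ such that:*

*(a) $g$ satisfies (P) and is not locally conformally flat;*

*(b) $g$ is flat near some point at which the mass of $G_g$ is negative;*

*(c) equation (1) has smooth solutions $u_j$ with $\max u_j\to\infty$.*

For example, the Paneitz threshold drops from $25$ to $5$, and the sixth-order threshold from $27$ to $7$. The range is optimal. Together with the known results for $N=1$, the theorem shows that for $n>2N$, non-round noncompact examples satisfying (P) exist exactly when $N\ge2$ or $n\ge25$. Part (b) shows that there is no positive mass theorem under (P) alone when $N\ge2$.

The examples of [GKW2] are in addition close to the round metric, coercive, and of positive mass. Ours are of a different kind. Positive mass is impossible in the new dimensions, by [GKW3]. We do not obtain closeness or coercivity, and we leave open whether coercive examples exist in those dimensions.

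The first step of the proof also gives the following result.

**Theorem 2.** *For $N\ge2$, every closed manifold of dimension $n>2N$ has a metric with $Q_g>0$.*

**Outline.** Section 3 constructs a metric for which the strong maximum principle fails. Section 4 turns it into metrics satisfying (P) whose mass almost vanishes along a curve. Section 5 produces a very degenerate zero of the mass, from which nondegenerate critical zeros can be split off repeatedly. Sections 6 and 7 place a bubble at each of them.

Several ideas come from earlier work. Superposing infinitely many perturbations follows [B]. Section 3.4 is modelled on Lohkamp's covering argument [L]. The narrow potential in Section 4 is a point interaction as in [AGHH]. A spectral obstruction to the maximum principle, related to Section 3.3, was used for $N=3$ on $S^2\times S^5$ in [GLW].

## 2. Preliminaries

From now on $N\ge2$ and $n>2N$. We use the following notation.

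- $\mathcal G$ is the set of smooth metrics on $M$ satisfying (P).
- $\Gamma(x)=\gamma|x|^{-2a}$, with $\gamma>0$, is the fundamental solution of $(-\Delta)^N$.
- $\chi$ denotes a cutoff function equal to $1$ near the origin of the chart in use.
- $(u\otimes v)(x,y)=u(x)v(y)$.

On a Euclidean ball in $(M,g)$ we have $G_g(x,y)=\Gamma(x-y)+H(x,y)$. The *regular part* $H$ is smooth, symmetric, and annihilated by $\Delta^N$ in each variable. The *mass* is $m(x)=H(x,x)$.

Besides standard elliptic theory, we use four facts.

**(F1)** [GJMS, Br] The operator $P_g$ is natural and self-adjoint, and $P_{u^{2/a}g}v=u^{-p}P_g(uv)$. It has the form $d^*S_gd+aQ_g$ with $S_g$ natural. In coordinates, each term contains $2N$ derivatives in total, shared between the metric and the argument.

**(F2)** [Go] If $\mathrm{Ric}_g=-(n-1)g$, then
$$P_g=\prod_{i=0}^{N-1}\big(-\Delta_g-(a+i)(n-1-a-i)\big).$$

**(F3)** [GKW2, §6.3] At the Euclidean metric,
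$$DQ[h]=\tfrac1{2(n-1)}(-\Delta)^{N-1}(\partial_i\partial_jh_{ij}-\Delta\operatorname{tr}h).$$
The Hessian of $\int Q_g\,dv_g$ there has symbol $-\hat c\,|\zeta|^{2N}$ on transverse trace-free tensors, with $\hat c>0$.

**(F4)** [GKW2, Proposition 4.1] For a suitable $c>0$, the functions $U_{\xi,\mu}=c\,\mu^a(\mu^2+|x-\xi|^2)^{-a}$ solve $(-\Delta)^NU=U^p$. The finite-energy kernel of the linearized equation is spanned by $\partial_\mu U$ and the $\partial_jU$.

Identify an operator $L$ on $(M,g)$ with the form $\int vLu\,dv_g$. Fix a background metric. Let $\|L\|_*$ be the infimum of $\max\|c_{jk}\|_\infty$ over all representations of this form as $\sum_{j,k\le N}\int c_{jk}(\nabla^ju,\nabla^kv)$. By (F1), the map $g\mapsto P_g$ is continuous from $C^{2N}$ to $\|\cdot\|_*$.

**Lemma 2.1.** *Let $L=P_g-V$, with $V$ smooth, be invertible with Green function $G>0$. If $\|P_{g_i}-L\|_*\to0$, then $g_i\in\mathcal G$ for large $i$, and $G_{g_i}/G\to1$ uniformly. In particular, $\mathcal G$ is $C^{2N}$-open.*

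*Proof.* The operators converge in norm as maps $W^{N,2}\to W^{-N,2}$. So $P_{g_i}$ is eventually invertible, and the norm $\delta_i$ of $P_{g_i}^{-1}-L^{-1}:L^{(p+1)/p}\to L^{p+1}$ tends to $0$.

On a small ball rescaled to unit size, $P_{g_i}$ has divergence form with bounded coefficients. Its top-order coefficients are uniformly close to those of $(-\Delta)^N$. The interior $W^{N,2n}$ estimate therefore gives
$$|u(x)|+r|\nabla u(x)|\le Cr^{-a}\|u\|_{L^{p+1}(B_r(x))}$$
whenever $P_{g_i}u=0$ on $B_r(x)$.

Let $d=\operatorname{dist}(x,y)$ and $r=cd$ with $c$ small. Apply the estimate to $P_{g_i}^{-1}F$ with $F$ supported in $B_r(y)$, dualize, and apply it again in $y$. This gives $|G_{g_i}|+d|\nabla G_{g_i}|\le Cd^{-2a}$, and the same holds for $G$. Averaging over $B_{\theta d}(x)\times B_{\theta d}(y)$ yields
$$|G_{g_i}-G|\le C(\theta+\delta_i\theta^{-2a})\,d^{-2a}$$
for every small $\theta$. Since $G\ge cd^{-2a}$, the lemma follows. ∎

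**Lemma 2.2.** *Let $V\ge0$ be smooth. There are smooth metrics $g_\ell$, equal to $g$ on $\{V=0\}$, such that $\|P_{g_\ell}-(P_g-V)\|_*\to0$.*

*Proof.* The function $V$ is a uniform limit of finite sums of squares $b^2$, where each $b$ is smooth with small support in $\{V>0\}$. The construction below preserves the volume form, so we can treat one square at a time.

In a chart, choose a smooth symmetric trace-free tensor $T$ with $|T|=1$ and $T(\nabla x_1,\cdot)=0$. For a function $\beta$ chosen below, put
$$g_\ell=g\exp\big(\ell^{-N}\beta(x)\cos(\ell x_1)\,g^{-1}T\big).$$

In $\int\langle S_gdu,dv\rangle$, the coefficient of $\partial^\alpha u\,\partial_jv$, where $1\le|\alpha|\le 2N-1$, changes by $O(\ell^{N-1-|\alpha|})$. Each further derivative of this change costs a factor $\ell$. There are two cases.

- If $|\alpha|\ge N$, move $|\alpha|-N$ derivatives off $u$. The resulting form has norm $O(1/\ell)$.
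- If $|\alpha|<N$, the part linear in $\beta$ is a sum of terms $\ell^kc(x)e^{\pm i\ell x_1}$ with $k\le N-1-|\alpha|$. Integrating the exponential by parts $N-|\alpha|$ times gives norm $O(1/\ell)$. The nonlinear part is already $O(1/\ell)$.

It remains to treat $a\int(Q_{g_\ell}-Q_g)uv$. Its linear part has the same shape with $k\le N$, and the term $k=N$ vanishes by (F3). So $N$ integrations by parts give norm $O(1/\ell)$.

The nonlinear part of $Q_{g_\ell}-Q_g$ is $c(x,\ell x_1)+O(1/\ell)$. Here $c(x,\cdot)$ is the trigonometric polynomial obtained by freezing $g,\beta,T$ at $x$ in the quadratic term. Its nonconstant modes contribute $O(1/\ell)$ after one integration by parts. By (F3), its mean is $-\frac14\hat c\beta^2|dx_1|^{2N}$. Choose $\beta$ so that this equals $-b^2/a$. ∎

## 3. Failure of the strong maximum principle

A *seed* on $M$ is a smooth pair $(g,\phi)$ with $\min\phi=0$ and $P_g\phi>0$ everywhere.

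**Proposition 3.1.** *Every closed connected $M^n$ has a seed.*

This implies Theorem 2, because $(\phi+\varepsilon)^{2/a}g$ has $Q>0$ for small $\varepsilon>0$.

### 3.1. A normal form

In a Euclidean chart, for $F$ supported near $0$, put
$$\mathcal SF=\chi\cdot\big(\Gamma*F-\text{its Taylor polynomial of degree 2 at }0\big).$$
Since $N\ge2$, we have $P\mathcal SF=F$ where $\chi=1$. Suppose that $F\to0$ in $L^t$ for some $t>n/(2N-2)$, with supports shrinking to $0$. Then $\mathcal SF\to0$ in $C^2$, and smoothly away from $0$. In particular $|\mathcal SF|\le o(1)|x|^2$.

**Lemma 3.2.** *If $M$ has a seed, then there are a smooth pair $(g,\phi)$ and a Euclidean chart centered at a point $o$ with the following properties. Both $\phi$ and $P_g\phi$ are positive off $o$, the function $P_g\phi$ vanishes to infinite order at $o$, and*
$$\phi=q+O(|x|^3),\qquad q=x_1^2+x_2^2+\sum_{i\ge3}q_ix_i^2,\quad q_i>1 .$$

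*Proof.* After adding a small nonnegative function, we may assume that $\phi$ has a single zero $o$. We may also assume that its quadratic part in normal coordinates is $\sum q_ix_i^2$ with $0<q_1<\dots<q_n$.

The formula $\Delta|x|^b=b(b+n-2)|x|^{b-2}$ gives $(-\Delta)^N|x|^3=c|x|^{3-2N}$ with $c>0$. So adding $\varepsilon\chi|x|^3$ to $\phi$ keeps $P\phi>0$ and makes $P\phi\asymp|x|^{3-2N}$ near $o$. Cutting off $g-\delta=O(|x|^2)$ in a tiny ball changes $P\phi$ there by $O(|x|^{4-2N})$. We may therefore assume that $g$ is Euclidean near $o$.

Take $\zeta\in C_c^\infty$ with $0\le\zeta<1$ off $0$, and with $1-\zeta$ vanishing to infinite order at $0$. For small $r$, subtract $\mathcal S(\zeta(\cdot/r)P\phi)$ from $\phi$. This preserves the quadratic part, and the positivity of $\phi$ and $P\phi$ off $o$. Now $P\phi$ is smooth and vanishes to infinite order at $o$, so $\phi$ is smooth.

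It remains to make $q_1=q_2$. Let $\rho$ be a smooth probability density concentrated near $e_1$ and symmetric about the $x_1$-axis. Let $\Theta$ be $\Gamma*\rho$ minus its Taylor polynomial of degree $1$ at $0$. Then $|\Theta|\le C\min(|x|,|x|^2)$. The quadratic part of $\Theta$ is $\theta_1x_1^2-\theta_2\sum_{i\ge2}x_i^2$, with $\theta_1,\theta_2>0$.

For $0<s\le q_1/(2C)$ and small $\lambda$, adding $s\lambda^2\chi\,\Theta(\cdot/\lambda)$ preserves all the positivity and vanishing properties. It raises $q_1$ by $s\theta_1$ and lowers the other $q_i$ by $s\theta_2$. Finitely many such steps give $q_1=q_2<q_3$. Finally, divide by $q_1$. ∎

### 3.2. Even $N$

Let $Z^{n-2}$ be a product of closed orientable hyperbolic surfaces, together with one closed orientable hyperbolic $3$-manifold if $n$ is odd. Scale the factors so that $\mathrm{Ric}=-(n-1)g_Z$.

The manifold $Z\times\mathbb R^2$ embeds in $\mathbb R^n$. Indeed, each factor embeds in Euclidean space in codimension two with trivial normal bundle; for the $3$-manifold, see [Hi]. These embeddings can be composed one factor at a time.

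Hence for any $T$ there is a metric on $M$ containing the Einstein region
$$[-T-1,T+1]\times S^1\times Z,\qquad dt^2+e^{2\sqrt{n-1}\,t}d\theta^2+g_Z .$$
Since $N$ is even, (F2) shows that $P$ acts on functions of $t$ as $\Pi(\partial_t)$, where
$$\Pi(s)=\prod_{i=0}^{N-1}\big(s^2+\sqrt{n-1}\,s+(a+i)(n-1-a-i)\big).$$
Each constant term is at least $(2n-3)/4>(n-1)/4$. So $\Pi(s)\ge c(1+|s|)^{2N}$ on $\mathbb R$.

Let $w(x)=-1/(1-x^2)$. Put $f=e^{Tw(t/T)}$ on $\Omega=\{|t|<T\}$, and $f=0$ elsewhere. Since $|w^{(j)}|\le C_j(1+|w'|)^j$, on $\Omega$ we have
$$Pf/f=\Pi(w')+O\big(T^{-1}(1+|w'|)^{2N}\big).$$
Fix $T$ so large that this is positive.

Choose $\tau\in C^\infty(M)$ with all its critical points in $\Omega$, and with $\min_{M\setminus\Omega}\tau=0$. On $M\setminus\Omega$,
$$Pe^{\Lambda\tau}=\big(\Lambda^{2N}|d\tau|^{2N}+O(\Lambda^{2N-1})\big)e^{\Lambda\tau}.$$
Take first $\Lambda$ and then $K$ large. Then $P(e^{\Lambda\tau}+Kf-c)>0$ on $M$ for all $c\in[0,1]$. The choice $c=\min(e^{\Lambda\tau}+Kf)\in(0,1]$ gives a seed.

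### 3.3. Odd $N\ge3$, on the sphere

It suffices to find a metric with $Q>0$ and $\ker P\ne0$. Then $1+tw$ is a seed for a nonzero $w\in\ker P$ and a suitable real $t$.

**Step 1: the metrics.** Put $d=n-1\ge2N$. For small $\varepsilon\ge0$, let
$$f(y)=1+\varepsilon y^2-y_+^d,\qquad \bar g=\frac{dy^2}{f}+f\,d\theta^2+\sigma_\varepsilon,\qquad -\infty<y\le y_\varepsilon .$$
Here $\sigma_\varepsilon$ is the simply connected $(n-2)$-dimensional space form of curvature $\varepsilon$. The number $y_\varepsilon\approx1$ is the zero of $f$. The angle $\theta$ has period $4\pi/|f'(y_\varepsilon)|$, so $\bar g$ is smooth at $y_\varepsilon$.

With $r=1/|y|$, the metric $g_+=y^{-2}\bar g$ equals $dr^2/A+A\,d\theta^2+r^2\sigma_\varepsilon$. For $y>0$ we have $A=r^2+\varepsilon-r^{3-n}$, the AdS–Schwarzschild metric. For $y<0$ we have $A=r^2+\varepsilon$, which is hyperbolic. Both satisfy $\mathrm{Ric}=-(n-1)g_+$.

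For $\varepsilon>0$, the second metric closes smoothly at $r=0$. We obtain a conformal class on
$$(D^2\times S^{n-2})\cup(S^1\times D^{n-1})=S^n .$$
It is smooth except at $y=0$, where it is $C^{d-1,1}$. We call functions of $y$ *invariant*.

**Step 2: invariant solutions.** For $0\le i<N$, put $s=a+i$ and $k=2N-2-2i$. Direct substitution shows that $|y|^sw(y)$ is annihilated by $\Delta_{g_+}+s(d-s)$ exactly when
$$(y^{-k}fw')'=y^{-k}\big(\varepsilon s(d-2-s)+s^2y_+^{d-2}\big)w. \tag{2}$$
In that case $P_{\bar g}(y^iw)=0$ for $y\ne0$, by (F1) and (F2).

The exponents of (2) at $0$ are $0$ and the odd number $k+1<d$. Since $f$ is even below order $d$, no logarithms occur, and the Frobenius series on the two sides agree below order $d$. In the exponent-$0$ series we take the coefficient of $y^{k+1}$ to be zero. We obtain solutions
$$e_j=y^j(1+O(y^2)),\qquad 0\le j<2N,$$
which are $C^{2N-1}$ across $0$. Equation (2) supplies $j=i$ and $j=2N-1-i$.

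Each equation (2) has a one-dimensional space of solutions regular at either end. The factors in (F2) are distinct, so these solutions span all invariant solutions regular at that end.

*The end $y_\varepsilon$.* For $\varepsilon=0$, the regular solution is $w={}_2F_1(\nu,\nu;1;1-y^d)>0$, where $\nu=s/d\in(0,\frac12)$. By Gauss's connection formula, its coefficients at the exponents $0$ and $k+1$ are
$$\frac{\Gamma_E(1-2\nu)}{\Gamma_E(1-\nu)^2}>0,\qquad \frac{\Gamma_E(2\nu-1)}{\Gamma_E(\nu)^2}<0,$$
where $\Gamma_E$ is Euler's function. By continuity, for small $\varepsilon$ the regular solutions are
$$e_i-c_ie_{2N-1-i},\qquad c_i\ge c>0,$$
and the one with $i=0$ is positive on $[0,y_\varepsilon]$.

*The end $-\infty$.* For $\varepsilon>0$, the regular solution behaves like $w\sim r^s$, so initially $w,w'>0$. Since $s<d-2$, equation (2) preserves these signs for all $y<0$. Thus $w(0)>0$. Rescaling $y$ by $\sqrt\varepsilon$ shows that the regular solutions are
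$$e_i+b_ie_{2N-1-i},\qquad b_i=O(\sqrt\varepsilon).$$

Fix a small $\varepsilon_0$ with $b_i+c_i>0$ for all $i$ and all $0<\varepsilon\le\varepsilon_0$. Then these $2N$ solutions have independent Cauchy data at $0$. The two with $i=0$ join to a positive function $u_0$. Its derivative of order $2N-1$ jumps by $-J$, where $J=(2N-1)!(b_0+c_0)>0$. Since $N$ is odd, $Pu_0=J\delta_0$.

**Step 3: smoothing.** Replace $y_+^d$ by $\eta(y/\delta)y^d$, where $\eta$ is smooth, $\eta=0$ on $(-\infty,0]$, and $\eta=1$ on $[1,\infty)$. The new metrics are smooth, and they are bounded in $C^{2N}$ as $\delta\to0$.

On invariant functions, $P$ is therefore an ordinary differential operator with bounded coefficients near $0$. Its transfer matrix across $[0,\delta]$ tends to the identity.

By Step 2, for small $\delta$ the operator $P$ is injective, hence invertible, on invariant functions. Let $\rho_\delta$ be a smooth probability density on $[0,\delta]$. The solution of $Pu=J\rho_\delta$ converges to $u_0$, so it is positive. Add a small multiple of the solution with a strictly positive invariant source. This gives $u>0$ with $Pu>0$.

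These estimates are uniform for $\varepsilon$ in any fixed interval $[\varepsilon_1,\varepsilon_0]$ with $\varepsilon_1>0$. So for small $\delta$, all these conformal classes contain a metric with $Q>0$.

**Step 4: a kernel.** Consider the unsmoothed metric with $\varepsilon=0$, on $\mathbb R^2\times\mathbb R^{n-2}$. Put
$$u=e_{N-2}-c_{N-2}e_{N+1}\quad(y\ge0),\qquad u=y^{N-2}\chi(y/R)\quad(y\le0).$$
This function is $C^N$, and its derivatives of order less than $N-2$ vanish at $0$. In Green's formula, the only surviving term at $0$ is $u^{(N-2)}(0)$ times the jump of $u^{(N+1)}$. So the quadratic form of $P$, per unit volume of $S^1\times\mathbb R^{n-2}$, takes the value
$$-c_{N-2}(N+1)!\,(N-2)!+O(R^{-3}).$$
This is negative for large $R$.

Cut off slowly in $\mathbb R^{n-2}$, smooth the result, and translate it. We obtain arbitrarily many disjointly supported test functions with negative energy.

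As $\varepsilon,\delta\to0$, our metrics converge on compact sets to this one, in $W^{2N,t}$ for every $t<\infty$. Hence the Morse index of $P$ tends to infinity. At $\varepsilon=\varepsilon_0$, the index is bounded independently of $\delta$, by Gårding's inequality.

Choose first $\varepsilon_1$ and then $\delta$ small. The index changes along $[\varepsilon_1,\varepsilon_0]$, so $P$ has a kernel for some $\varepsilon$ in this interval. With Step 3, this gives a seed on $S^n$.

### 3.4. Odd $N\ge3$, on any manifold

Take $(S^n,g,\phi,o)$ as in Lemma 3.2. For large $C$ and small $\lambda$, the function
$$u=\phi+\lambda^2\chi\cdot(C\Gamma(\cdot/\lambda)-1)$$
satisfies $u>0$ and $Pu>0$ off $o$.

Invert at $o$ and rescale. For each $b>0$ we get a metric $g_b$ on $\mathbb R^n$ that is Euclidean outside a *core* ball of radius $Cb^{1/(2a)}$. We also get a function $u_b\ge c>0$ such that $Pu_b>0$ everywhere, $Pu_b\ge cb^{-N/a}$ on the core, and
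$$u_b=1-b\Gamma+O(b^{1+1/a}|x|^{-2a-2})$$
outside the core. The expansion may be differentiated.

Write $(-\Delta)^N(\chi\Gamma)=\delta_0-F$. Then $F\in C_c^\infty$ and $\int F=1$. Let $\{z\}$ be a maximal $\eta$-separated set in $\mathbb R^n$, and let $b_z\asymp\eta^n$ be the volumes of its Voronoi cells. Fix $\eta$ so small that the Riemann sum $\sum b_zF(x-z)$ is at least $\frac12$ for every $x$ and every such set.

For small $\varepsilon$, insert the core of $g_{\varepsilon b_z}$ at each $z$, and put
$$v=1+\sum_z\big(\chi\cdot(u_{\varepsilon b_z}-1)\big)(\cdot-z).$$
Then $v\ge c/2$. Outside the cores, $Pv\ge\varepsilon/2-o(\varepsilon)$. In a core, $Pv\ge c'\varepsilon^{-N/a}-O(\varepsilon^{1-N/a})$. So for a fixed small $\varepsilon$, both $v$ and $Pv$ have positive lower bounds. These bounds are independent of the set $\{z\}$ and of rotations of the inserted pieces.

Now do the same on $(M,R^2g')$, with $g'$ arbitrary, using normal coordinates at the points $z$. As $R\to\infty$, the construction approaches the Euclidean one in $C^{2N}$, uniformly on balls of fixed radius. Hence $M$ has a metric with $Q>0$.

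Finally, join $M$ to the seed on $S^n$ at a point where the seed function is positive. At both gluing points, add $\varepsilon\chi|x|^{-a}$ to the positive function, in normal coordinates. This keeps $Pu>0$, because $(-\Delta)^N|x|^{-a}$ is a positive multiple of $|x|^{-a-2N}$. Near the punctures, the two metrics $u^{2/a}g$ are smoothly asymptotic to the same round cylinder, which has $Q>0$. Gluing far out, with function $1$ on the neck, gives a seed on $M\#S^n=M$. This completes the proof of Proposition 3.1. ∎

## 4. Positive Green functions with almost vanishing mass

Fix $(g,\phi,o)$ on $M$ as in Lemma 3.2, with $\chi$ supported in the Euclidean chart.

**Lemma 4.1.** *We can change $\phi$, keeping $\phi>0$ off $o$ and $\phi=q+O(|x|^3)$, so that the following hold. The function $V=P\phi/\phi$ is smooth and nonnegative, vanishes near $o$, and is positive on the closure of $\{\chi\ne1\}$. Moreover, $\ker(P-V)=\mathbb R\phi$.*

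*Proof.* Among the functions satisfying Lemma 3.2 with the given germ at $o$, choose one that minimizes $\dim\ker L$, where $L=P-P\phi/\phi$. We claim that this kernel is $\mathbb R\phi$.

Replace $\phi$ by $\phi+t\eta$ with $\eta\in C_c^\infty(M\setminus\{o\})$. The potential has derivative $L\eta/\phi$ at $t=0$. By minimality, all zero eigenvalues remain zero for small $t$. So $\int w^2L\eta/\phi=0$ for each $w\in\ker L$. This says that $L(w^2/\phi)=0$ off $o$.

Suppose that $w(o)\ne0$. Rescaling at $o$ gives $\Delta^N(1/q)=0$. On the other hand,
$$q^{2N+1}\Delta^N(1/q)\equiv(2N)!\,|\nabla q|^{2N}\pmod q$$
as polynomials. At the complex point $(\sqrt{q_3},0,i,0,\dots,0)$, the polynomial $q$ vanishes and $|\nabla q|^2$ does not. This is a contradiction.

Hence $w(o)=0$ and $w^2/\phi$ is bounded. Since $n>2N$, the singularity is removable, so $w^2/\phi\in\ker L$. Thus $\phi^{-1}\ker L$ is a finite-dimensional algebra of continuous functions on the connected set $M\setminus\{o\}$. It therefore consists of constants, which proves the claim.

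Finally, subtract $\mathcal S(\chi(\cdot/r)P\phi)$ from $\phi$. The new potential vanishes near $o$, has the required signs, and converges uniformly to the old one as $r\to0$. So the kernel remains one-dimensional for small $r$. ∎

Choose $b>0$ with $\min_{r>0}\big(2\gamma r^{-2a}+3b(r^2-1)\big)=0$. On $\mathbb R^n\setminus\{0\}$, define
$$\alpha=2\Gamma+3b(q-1),\qquad\beta=2\Gamma+b(q-1),\qquad H_*=\frac{\alpha\otimes\beta+\beta\otimes\alpha}{2b}.$$
Then $\alpha\ge0$ vanishes exactly on a circle in the $(x_1,x_2)$-plane, where its Hessian has rank $n-1$. Also $\beta=(\alpha+4\Gamma)/3>0$. Fix a point $x_0$ on the circle, and a small ball $B$ centered at $x_0$.

**Proposition 4.2.** *There are metrics $g_i\in\mathcal G$, each containing an isometric copy of $B$ and not locally conformally flat outside $\bar B$, whose regular parts converge smoothly to $H_*$ on $\bar B\times\bar B$. Moreover, there are positive functions $\beta_i$ on $M$ and constants $c,C>0$ independent of $i$ such that*
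$$G_{g_i}\ge c\,\beta_i\otimes\beta_i,\qquad\int_BG_{g_i}(x,z)\,dz\le C\beta_i(x). \tag{3}$$

*Proof.* We first construct a potential depending on a parameter $\lambda\to0$.

**Step 1: a negative rank-one term.** Take a smooth $f\ge0$ supported outside $\operatorname{supp}\chi$, with $\int f\phi=1$. Let $\varepsilon$ be the small positive root of $\varepsilon(1-\varepsilon)=\lambda^{2a+4}/b$. Put
$$\phi_\lambda=\phi-\lambda^2\chi,\qquad V_\lambda=\frac{P\phi_\lambda+\varepsilon f}{\phi_\lambda},\qquad L_1=P-V_\lambda .$$
The numerator of $V_\lambda$ vanishes on a fixed neighborhood of $o$, and we set $V_\lambda=0$ there. Then $V_\lambda\ge0$, $V_\lambda\to V$ smoothly, and $L_1\phi_\lambda=-\varepsilon f$.

By Lemma 4.1, the operator $P-V+f\otimes f$ is invertible. So $K=(L_1+f\otimes f)^{-1}$ exists for small $\lambda$. Uniformly in $\lambda$, its kernel satisfies $-C\le K\le C\operatorname{dist}^{-2a}$, and $K(x,y)=\Gamma(x-y)+O(1)$ near $(o,o)$.

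We have $Kf=\phi_\lambda/(1-\varepsilon)$. The rank-one inversion formula shows that $L_1$ is invertible, with Green function $G_1$ given by
$$\lambda^{2a}G_1=\lambda^{2a}K-b\,\psi\otimes\psi,\qquad\psi=\lambda^{-2}\phi_\lambda .$$

Let $D=B_{\lambda^2}(o)$; on $D$ we have $\psi=-1+o(1)$. Fix a large $R$. For $y\in D$ and small $\lambda$, the following hold with constants independent of $R$.

- **(I)** If $|x|\le\lambda/R$, then $\lambda^{2a}K(x,y)\ge cR^{2a}$ and $|\psi(x)|\le2$.
- **(II)** If $\lambda/R\le|x|\le R\lambda$, then $\lambda^{2a}K(x,y)=\Gamma(x/\lambda)+o(1)$ and $\psi(x)=q(x/\lambda)-1+o(1)$.
- **(III)** For all other $x\in M$, we have $|\lambda^{2a}K(x,y)|\le C$ and $\psi(x)\ge cR^2$.

Since $\Gamma+b(q-1)=(\alpha+\beta)/4>0$, it follows that $G_1>0$ on $M\times D$.

**Step 2: a positive rank-one term.** Let $\rho$ be a fixed smooth probability density, rescaled to have support in $D$. Put
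$$\omega=G_1\rho>0,\qquad Z=\int\omega\rho,\qquad d\pi=\frac{\omega\rho}{Z}\,dx,\qquad k=\frac{ZG_1}{\omega\otimes\omega}.$$
Then $\int k(x,\cdot)\,d\pi=1$ for all $x\in M$. On $D$ we have $\omega\asymp Z\asymp\lambda^{-4a}$. Hence $k\ge\epsilon_0$ on $D\times D$, with $\epsilon_0\in(0,1)$ independent of $\lambda$.

Let $k_j$ be the $j$-fold iterate of $k$ with respect to $\pi$. On $D\times D$, write $k=\epsilon_0+(1-\epsilon_0)k'$, where $k'$ is a symmetric Markov kernel. Expanding the iterates gives, for $j\ge0$ and $x,y\in M$,
$$0\le k_{j+2}(x,y)-1+(1-\epsilon_0)^j\le(1-\epsilon_0)^j\sup_Dk(\cdot,y).\tag{4}$$

Let $\kappa=4\lambda^{2a}/b$, and define $\theta\in(0,1)$ by $\theta/(1-\theta)=\kappa Z+1/\epsilon_0$. Set $L=L_1-\theta\rho/\omega$. Since $k$ is Markov and $\theta<1$, the operator $L$ is invertible. Its Green function is the Neumann series
$$G=Z^{-1}(\omega\otimes\omega)\sum_{j\ge0}\theta^jk_{j+1}.$$
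By (4),
$$G=G_1+\kappa\,\omega\otimes\omega+E,\qquad 0\le E(x,y)\le\frac{\omega(x)\omega(y)}{\epsilon_0Z}\sup_Dk(\cdot,y).$$

**Step 3: positivity.** Put $\alpha_\lambda=2\lambda^{2a}\omega+b\psi$ and $\beta_\lambda=2\lambda^{2a}\omega-b\psi$. Then
$$\lambda^{2a}G=\lambda^{2a}K+\frac{\alpha_\lambda\otimes\beta_\lambda+\beta_\lambda\otimes\alpha_\lambda}{2b}+\lambda^{2a}E.\tag{5}$$
In region (II), after rescaling, $\alpha_\lambda\to\alpha$ and $\beta_\lambda\to\beta$ uniformly. By (I)–(III), we have $\beta_\lambda\ge c>0$ and $-o(1)\le\alpha_\lambda/\beta_\lambda\le C$ on $M$. Outside (II), we have $\alpha_\lambda/\beta_\lambda\ge\frac12$.

If $x$ or $y$ lies outside (II), the middle term of (5) is at least $c\beta_\lambda(x)\beta_\lambda(y)$, and the first is at least $-o(1)$. If both lie in (II), the first term is at least $c>0$, and the middle term is at least $-o(1)$. In all cases, $\lambda^{2a}G\ge c\,\beta_\lambda\otimes\beta_\lambda$.

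For $y$ in (II), we have $\sup_Dk(\cdot,y)\le C$, so $\lambda^{2a}E(x,y)\le C\lambda^{2a}\beta_\lambda(x)$. Thus (5) gives
$$\int_B\lambda^{2a}G(x,\lambda z)\,dz\le C\beta_\lambda(x).$$
It also gives $\lambda^{2a}G(\lambda x,\lambda y)-\Gamma(x-y)\to H_*$ uniformly near $\bar B\times\bar B$. Elliptic estimates make this convergence smooth.

**Step 4: from potentials to metrics.** The potential $V_\lambda+\theta\rho/\omega$ is smooth, nonnegative, and zero near $\lambda\bar B$. By Lemmas 2.2 and 2.1, there is a metric in $\mathcal G$, Euclidean near $\lambda\bar B$, whose Green function has ratio to $G$ as close to $1$ as we wish. By elliptic estimates, the regular parts are then also as close as we wish.

A further small perturbation elsewhere makes the Weyl tensor nonzero. Multiply the metric by $\lambda^{-2}$, and let $\lambda=\lambda_i\to0$. ∎

Note that $\int\phi_\lambda L\phi_\lambda<0$. So the construction gives (P) without coercivity.

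## 5. Prescribing jets of the mass

Let $H$ be smooth and symmetric on the square of a Euclidean ball, and annihilated by $\Delta^N$ in each variable. Put $G=\Gamma(x-y)+H$ and $G_x=G(x,\cdot)$. For a small symmetric tensor $h$ compactly supported in the ball, put
$$E_h=\sqrt{\det(\delta+h)}\,P_{\delta+h}-(-\Delta)^N,$$
and define
$$G^h(x,y)=G(x,y)-\big\langle G_x,(1+E_hG)^{-1}E_hG_y\big\rangle,\qquad y\notin\operatorname{supp}h.\tag{6}$$
The inverse is a Neumann series on Hölder functions supported in $\operatorname{supp}h$.

If $H$ comes from a metric $g$, then $P_{g+h}$ is invertible, and (6) gives its Green function for all $x\in M$ and $y\in M\setminus\operatorname{supp}h$. For general $H$, formula (6) still defines a regular part $H^h$ and a mass $m^h$ off $\operatorname{supp}h$. They depend smoothly on $(H,h)$.

Call $x_0$ a *$k$-point* of $H$ if:

1. $m(x_0)=0$, and $\nabla m=O(t^{k-1})$ along some smooth regular curve passing through $x_0$ at $t=0$;
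2. $\nabla^2m(x_0)$ is nonnegative of rank $n-1$;
3. $\nabla_y^2H(x_0,x_0)$ is not a multiple of the identity.

The point $x_0$ of Section 4 is a $k$-point of $H_*$ for every $k$. Indeed, $m=\alpha\beta/b$ and $H_*(x_0,\cdot)=\beta(x_0)\alpha/(2b)$.

Let $k\ge n+5$. At a $k$-point, use orthonormal coordinates $x=(t,x')$ centered there, with $e_1$ tangent to the curve. Then $e_1$ spans $\ker\nabla^2m(0)$.

**Lemma 5.1.** *There are smooth tensors $h_\sigma$, linear in $\sigma\in\mathbb R^{k+4}$ and supported in $\{3<|x|<4\}$, with the following property. For $h=r^{k-2}h_\sigma(\cdot/r)$ and $|t|\le\frac32$, put*
$$\bar m(t)=r^{-k}\min_{|x'|\le1}m^h(rt,rx'),\qquad J_r(\sigma)=\Big((\bar m^{(j)}(0))_{0\le j\le k},\ (\bar m^{(j)}(1))_{0\le j\le2}\Big).$$
*For bounded $\sigma$ and small $r$, the minimizer is unique, nondegenerate, and $o(1)$. As $r\to0$, the map $J_r$ converges in $C^1_{\rm loc}$ to a translation of $\mathbb R^{k+4}$.*

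*Proof.* By symmetry, $H$ and its gradient vanish at $(0,0)$. Its quadratic part is
$$A(y-x)+\tfrac12\nabla^2m(0)(x,y),$$
where $A$ is the quadratic part of $H(0,\cdot)$. The second term vanishes for $x=te_1$. By condition 3, the harmonic part $A_0$ of $A$ is nonzero.

Let $\dot E_h$ be the linearization of $E_h$, and let $\Gamma_x=\Gamma(\cdot-x)$. Inversion about $x$ turns $\Gamma_x$ into a constant. So (F3) gives $\langle\Gamma_x,\dot E_h\Gamma_x\rangle=0$ for $x\notin\operatorname{supp}h$.

Rescale (6) by $r$. The rescaled regular part is $O(r^{2a+2})$, and the terms quadratic in $h$ are $O(r^{2k-4})$. Since $k>2a+4$, we obtain
$$m^h(rx)=m(rx)+r^k\big(\Psi_\sigma(x)+o(1)\big)\tag{7}$$
smoothly in $(x,\sigma)$ for $|x|\le2$. Here $\Psi_\sigma$ is smooth, and
$$\Psi_\sigma(te_1)=-2\big\langle A(\cdot-te_1),\dot E_{h_\sigma}\Gamma_{te_1}\big\rangle=\int\langle h_\sigma(y),T(y-te_1)\rangle\,dy.$$
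The tensor $T$ is obtained by integration by parts. It is real-analytic off $0$ and homogeneous of degree $2-n$.

We claim that $T\not\equiv0$. Inversion sends $A$ to $A^*=|z|^{-2a-4}A(z)$, and it sends $h$ to an arbitrary test tensor $h^*$ on $\mathbb R^n\setminus\{0\}$. By (F3) and $\Delta^NA^*=0$, the pairing $\langle A,\dot E_h\Gamma\rangle$ is a nonzero multiple of $\int\langle h^*,\nabla^2\Delta^{N-1}A^*\rangle$. Direct differentiation gives
$$\Delta^{N-1}A^*=\Big(\prod_{j=1}^{N-1}2j(2j-n-2)\Big)|z|^{-n-2}A_0(z).$$
This function has nonzero Hessian, which proves the claim.

Since $T$ decays at infinity, $\partial_1^jT\not\equiv0$ for every $j$. Consider the $k+4$ tensors
$$\partial_1^jT\quad(0\le j\le k),\qquad(\partial_1^jT)(\cdot-e_1)\quad(0\le j\le2).$$
They are linearly independent, because their singularities have different orders or different locations. By analyticity, they remain independent on $\{3<|x|<4\}$. So we can choose $h_\sigma$ such that the listed derivatives of $t\mapsto\Psi_\sigma(te_1)$ equal $\sigma$.

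Finally, $r^{-2}m(rx)$ converges to a positive definite quadratic form in $x'$. By condition 1, the local minimum of $m(t,\cdot)$ is $ct^k+O(t^{k+1})$ for some $c\in\mathbb R$. The implicit function theorem and (7) now give $\bar m(t)\to ct^k+\Psi_\sigma(te_1)$, smoothly in $(t,\sigma)$. ∎

These perturbations preserve condition 3 near $0$, since they change $\nabla^2_yH$ by $o(1)$ there. So if the first $k+1$ entries of $J_r(\sigma)$ vanish, the minimizer at $t=0$ is a $(k+1)$-point of $H^h$. The required curve is the curve of minimizers.

**Corollary 5.2.** *Some non-locally-conformally-flat metric in $\mathcal G$ has an $(n+5)$-point.*

*Proof.* Apply Lemma 5.1 to $H_*$, with $k=n+5$. Here $J_r(0)=0$. Fix a small $r$ for which $DJ_r(0)$ is invertible.

Replace $H_*$ by the regular parts of the metrics $g_i$ from Proposition 4.2. The resulting maps converge to $J_r$ in $C^1$ near $0$, so they have zeros $\sigma_i\to0$. The corresponding tensors $h_i$ tend to $0$ smoothly and are supported in a fixed compact subset of a ball $B'\Subset B$. The metrics $g_i+h_i$ have $(n+5)$-points. It remains to check that their Green functions $G_i'$ are positive.

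If $y\notin B'$, interior estimates and (3) bound all derivatives of $G_{g_i}(\cdot,y)$ on $\operatorname{supp}h_i$ by $C\beta_i(y)$. Then (6) and (3) give
$$|G_i'-G_{g_i}|(x,y)\le o(1)\beta_i(x)\beta_i(y)\le o(1)\,G_{g_i}(x,y)\qquad\text{for all }x.$$
By symmetry, the same holds if $x\notin B'$.

If $x,y\in B'$, then $G_{g_i}\ge c|x-y|^{-2a}$, because $H_*\ge0$. By the Neumann series, the two inverses are uniformly bounded and differ by $o(1)$ as maps $L^{(p+1)/p}(B)\to L^{p+1}(B)$. The local argument of Lemma 2.1 gives $|G_i'-G_{g_i}|\le o(1)|x-y|^{-2a}$. So $G_i'>0$ for large $i$. ∎

**Corollary 5.3.** *Let $g\in\mathcal G$ have a $k$-point, with $k\ge n+5$. Let $\mathcal U$ be a neighborhood of this point, and let $\delta>0$. There are a smooth family $g^s\in\mathcal G$, $|s|\le1$, and a ball $\tilde B\Subset\mathcal U$ on which every $g^s$ is Euclidean, such that:*

- *$g^s=g$ outside $\mathcal U$, and $\|g^s-g\|_{C^{k-3}}<\delta$;*
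- *each $g^s$ has a $(k+1)$-point in $\mathcal U$ outside the closure of $\tilde B$;*
- *the mass of $g^s$ has a nondegenerate local minimum $\xi_s\in\tilde B$, depending smoothly on $s$, with value $cs$ for a constant $c>0$.*

*Proof.* For small $r$, solve $J_r(\sigma_s)=(0,\dots,0;\,s,0,1)$. The solutions $\sigma_s$ are bounded and smooth in $s$. The perturbation is $O(r)$ in $C^{k-3}$, and $k-3\ge2N$. So $g^s\in\mathcal G$ by Lemma 2.1. Take $\tilde B=B_{r/2}(re_1)$ and $c=r^k$. ∎

## 6. Bubbles at critical zeros of the mass

**Lemma 6.1.** *Let $g^0\in\mathcal G$ be Euclidean on $B_{4R}=B_{4R}(\xi_0)$. Let $\mathcal N$ be a small $C^{2N}$-neighborhood of $g^0$ among the smooth metrics equal to $g^0$ on $B_{4R}$. There are $\mu_0,c>0$ and a continuous map*
$$F:\mathcal N\times\bar B_R\times[0,\mu_0]\to\mathbb R^{n+1},\qquad F(g,\xi,0)=\big(a\,m_g(\xi),\tfrac12\nabla m_g(\xi)\big),$$
*such that each zero of $F$ with $\mu>0$ gives a smooth solution of (1) with $\max u\ge c\mu^{-a}$.*

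*Proof.* All estimates are uniform in $(g,\xi)$ as $\mu\to0$, by Lemma 2.1. Take $\chi\in C_c^\infty(B_{4R})$ equal to $1$ on $B_{3R}$. Put $U=U_{\xi,\mu}$ and $\tilde U=P_g^{-1}(\chi U^p)$.

*The approximate solution.* We have $\mu^{-a}\chi U^p\to c_0\delta_\xi$ with $c_0>0$. Hence $\mu^{-a}\tilde U\to c_0G_\xi$ smoothly on $\operatorname{supp}\nabla\chi$. Since $U=\Gamma*U^p$, we also have $\tilde U=\chi U+O(\mu^a)$, with the same bound for derivatives on $B_{2R}$. Therefore
$$\|P\tilde U-\tilde U^p\|_{L^{(p+1)/p}}\le C\mu^a\big\|\chi U^{p-1}+\mu^{2N}\big\|_{L^{(p+1)/p}}=o(\mu^a).$$

*The reduction.* Let $Z_0=\mu\partial_\mu U$ and $Z_j=\mu\partial_jU$. Put $Y_j=\zeta((x-\xi)/\mu)\,U^{p-1}Z_j$, where $\zeta\ge0$ is a fixed radial bump. The matrix $\int Y_iZ_j$ is constant, diagonal and positive. Let
$$\mathcal X=\Big\{w\in W^{N,2}:\int Y_jw=0\text{ for }0\le j\le n\Big\}.$$

The operator $P-p\tilde U^{p-1}:\mathcal X\to\mathcal X^*$ is uniformly invertible for small $\mu$. Since it has index zero, failure would give a sequence $\mu\to0$ and unit vectors $w\in\mathcal X$ with
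$$(P-p\tilde U^{p-1})w-\sum c_jY_j\to0 .$$
Testing with $\chi Z_j$ gives $c_j\to0$. By (F4) and the orthogonality conditions, the rescaled functions $w$ converge weakly to $0$. Thus $\tilde U^{p-1}w\to0$ in $L^{(p+1)/p}$, and so $Pw\to0$. This contradicts the invertibility of $P$.

The contraction principle now gives $u=\tilde U+w$, continuous in $(g,\xi,\mu)$, with
$$Pu-u_+^p=\sum c_iY_i,\qquad\|w\|_{W^{N,2}}=o(\mu^a).$$
Since $u_+^{p-1}\in L^{n/(2N)}$ is a sum of a small part and a bounded part, the usual bootstrap gives $u\in C^{2N}$.

*The reduced equations.* Let $X_0=(x-\xi)\cdot\nabla+a$ and $X_j=\partial_j$. For $\mu>0$, define
$$F_j=c_0^{-2}\mu^{-2a}\int\chi\,(Pu-u_+^p)\,X_ju .$$
The matrix with columns $-\int Y_iX_0u$ and $\mu\int Y_iX_ju$ converges to $\int Y_iZ_j$. So $F=0$ forces all $c_i=0$. Then $u=G_g(u_+^p)$ is positive, hence smooth. Since $\int_{B_\mu(\xi)}u^{p+1}\ge c$, we have $\max u\ge c\mu^{-a}$.

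*The limit $\mu\to0$.* By translation and dilation invariance, $\int(-\Delta)^Nv\,X_jv=0$ for compactly supported $v$. Consider the quadratic form
$$\mathcal Q_j(v)=\int\chi\,(-\Delta)^Nv\,X_jv .$$
Its symmetrized operator is supported on $\operatorname{supp}\nabla\chi$. It has order at most $2N$, because the terms of odd order $2N+1$ cancel. So $\mathcal Q_j$ is continuous for the $W^{N,2}$ norm near that set.

Since $a(p+1)=n$, the nonlinear term in $F_j$ also integrates by parts onto $\operatorname{supp}\nabla\chi$. It contributes $O(\mu^{n-2a})=o(1)$. Hence $F_j\to\mathcal Q_j(G_\xi)$.

To evaluate this, take $v=\Gamma*\rho+H(\xi,\cdot)$ with smooth $\rho\to\delta_\xi$. By invariance, $\int\rho\,X_j(\Gamma*\rho)=0$. So $\mathcal Q_j(G_\xi)$ is the value of $X_jH(\xi,\cdot)$ at $\xi$. This is $a\,m(\xi)$ for $j=0$, and $\frac12\partial_jm(\xi)$ for $j\ge1$. ∎

**Lemma 6.2.** *Let $g^s$ and $\tilde B$ be as in Corollary 5.3. Suppose that the solutions of (1) for $g^0$ are uniformly bounded. Then for every $\Lambda$ there is an $s$ with the following property. Every smooth metric that equals $g^s$ on $\tilde B$ and is sufficiently $C^{2N}$-close to $g^s$ has a solution of (1) with $\max u\ge\Lambda$.*

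*Proof.* Choose $R$ so that $B_{4R}(\xi_0)\subset\tilde B$ and $\nabla^2m_{g^0}>0$ on $\bar B_R$. Choose $\mu_1$ so small that:

- $c\mu_1^{-a}\ge\Lambda$;
- $F(g^0,\cdot,\cdot)\ne0$ on $\partial B_R\times[0,\mu_1]$;
- $F(g^0,\cdot,\cdot)\ne0$ on $\bar B_R\times\{\mu_1\}$.

The second condition can be met because $\nabla m_{g^0}\neq0$ on $\partial B_R$, and the third by the boundedness assumption. Both persist for $g^s$ when $|s|\le s_0$ and $s_0$ is small.

Consider $(s,\xi,\mu)\mapsto F(g^s,\xi,\mu)$ on the boundary of $[-s_0,s_0]\times\bar B_R\times[0,\mu_1]$. This is a map from an $(n+1)$-sphere to $\mathbb R^{n+1}$, so its degrees at $0$ over the faces sum to zero. Zeros occur only in the interiors of the faces $s=\pm s_0$ and $\mu=0$.

On the face $\mu=0$, the only zero is $(0,\xi_0)$, and it is nondegenerate. So $F(g^s,\cdot,\cdot)$ has nonzero degree on $B_R\times(0,\mu_1)$ for $s=s_0$ or $s=-s_0$. This degree is unchanged under small perturbations within $\mathcal N$, and Lemma 6.1 applies. ∎

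## 7. Proof of Theorem 1

Suppose that every smooth metric satisfying (a) and (b) has a uniformly bounded set of solutions of (1).

We construct metrics $g_j$, disjoint closed balls $B_0,\dots,B_j$ on which $g_j$ is Euclidean, and numbers $\delta_j>0$, with two properties.

1. The metric $g_j$ has an $(n+5+j)$-point outside $B_0\cup\dots\cup B_j$.
2. Every smooth metric $g$ that equals $g_j$ on these balls and has $\|g-g_j\|_{C^{2N}}\le\delta_j$ satisfies (a) and (b). If $j\ge1$, it also has a solution of (1) with $\max u\ge j$.

For $j=0$, apply Corollary 5.3 to the metric of Corollary 5.2. Take $s=-1$, and let $B_0$ be the closure of $\tilde B$. The resulting metric has negative mass at a point of $\tilde B$. By Lemma 2.1, property 2 holds for small $\delta_0$.

Given $g_j$, apply Corollary 5.3 with $\mathcal U$ disjoint from the balls and with $\delta=\delta_j/2$. By property 2, the metric $g^0$ satisfies (a) and (b), so its solutions are bounded. Apply Lemma 6.2 with $\Lambda=j+1$. Let $g_{j+1}=g^s$, and let $B_{j+1}$ be the closure of $\tilde B$. Both properties then hold for a sufficiently small $\delta_{j+1}\le\delta_j/2$.

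By construction,
$$\|g_{j+1}-g_j\|_{C^{n+2+j}}\le\delta_j/2\le2^{-j-1}\delta_0 .$$
So the $g_j$ converge in $C^\infty$ to a metric $g$. For every $j$, this metric equals $g_j$ on $B_0\cup\dots\cup B_j$, and $\|g-g_j\|_{C^{2N}}\le\delta_j$. Hence $g$ satisfies (a) and (b), and it has solutions with $\max u\ge j$ for every $j$. This contradiction proves the theorem. ∎
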